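# Compressed Counting in Optimal Space

Claude

*Autonomous unpublished manuscript*

## Abstract

*Compressed Counting (CC)* estimates the $\alpha$th frequency moment $F_{(\alpha)}$ of a non-negative data stream from skewed stable random projections. Li showed that $O(1/\epsilon)$ projections give relative error $\epsilon$ as $\Delta=|\alpha-1|\to0$. We determine the optimal cost of this task, both in projections and in bits, uniformly for $\alpha$ in any compact subinterval of $(0,2)$.

For failure probability $\delta$, the optimal number of projections among **all linear sketches** is
$$\Theta\left(1+\frac{\log(1/\delta)}{\log(1+\epsilon^2/\Delta^2)}\right).$$

For insertion-only streams of size $n$, and for streams with bounded deletions, the optimal number of bits kept between updates by **any one-pass algorithm** is
$$\Theta\left(\Delta^2/\epsilon^2+\log n\right),$$
when $\epsilon/\Delta$ lies between $n^{-1/2}$ and a small constant. For fixed $1<\alpha<2$, the best previous bound was $O(\epsilon^{-2}\log n)$, and it was open whether this product is necessary, as it is at $\alpha=2$. Our algorithm spends a constant number of bits per projection on average. It uses either a random oracle or a non-uniform table.

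Because the constants do not deteriorate as $\Delta\to0$, we also obtain the optimal space for additive estimation of the Shannon entropy.

## 1 Introduction

Let $A_t\in\mathbb R^D$ be a signal that changes with time $t$, and let $A$ be its value when it is queried. We wish to approximate
$$F_{(\alpha)}=\sum_{i=1}^D A[i]^\alpha$$
within a factor $1\pm\epsilon$. For non-negative data, one counter gives $F_{(1)}$ exactly. Compressed Counting [16] showed that nearby moments are also cheap. This paper determines how cheap they are.

Throughout, we fix $a\in(0,1/2]$ and set
$$\alpha\in[a,2-a]\setminus\{1\},\qquad \Delta=|\alpha-1|,\qquad \nu=\epsilon/\Delta,\qquad \sigma=F_{(\alpha)}^{1/\alpha},$$
where $0<\epsilon<1$. Up to a constant factor, $\nu$ is the resulting additive error in the Rényi entropy. The positive constants $c,C$, and those in $O(\cdot)$, may change from line to line. They depend only on $a$ and on the parameter $\rho$ below, and never on $\Delta$. We assume $A\ne0$, which the counter $F_{(1)}$ can check.

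### 1.1 The Data Models

Starting from $A_0=0$, update $t\le m$ adds $I_t$ to coordinate $i_t$. As in [16], we require only that the final vector $A=A_m$ be non-negative. We use two measures of cost.

**Sample complexity.** A *linear sketch* with $k$ projections is a random pair $(S,\Phi)$, with $S\in\mathbb R^{k\times D}$ and $\Phi$ measurable. It is *$(\epsilon,\delta)$-accurate* if
$$\Pr\left(|\Phi(SA)-F_{(\alpha)}|>\epsilon F_{(\alpha)}\right)\le\delta\qquad\text{for every real }A\ge0 .$$
Deletions are unrestricted. This is the setting of [16].

**Space complexity.** Here the updates are integers, and $D,m,|I_t|\le n$ with $n\ge2$. Let $\bar A[i]=\sum_{t:i_t=i}|I_t|$. Following [13], a stream has *bounded deletions* if $\|\bar A\|_\alpha\le\rho\sigma$ for a constant $\rho$. The *cash register* (insertion-only) model has $\rho=1$.

Space means the number of bits kept between updates, which is the quantity that the known lower bounds address. The next state may be any randomized function of the current state and update. Random bits that are to be reused must be stored.

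### 1.2 Skewed Stable Random Projections

Put $\tau=\tan(\pi\alpha/2)$. Since $|\tau|=\cot(\pi\Delta/2)$, we have $c\le\Delta|\tau|\le C$. The law $S(\alpha,1,F)$ has characteristic function
$$\exp\left(-Fs^\alpha(1-\mathrm i\tau)\right),\qquad s>0 .$$
CC draws i.i.d. entries $r_{ij}\sim S(\alpha,1,1)$ and maintains $x_j(t)=\sum_i r_{ij}A_t[i]$. The final values $x_j=x_j(m)$ are i.i.d. with law $S(\alpha,1,F_{(\alpha)})$, which is the law of $\sigma r_{11}$.

The difference $w$ of two independent entries is symmetric stable, with characteristic function $e^{-2|s|^\alpha}$. So the difference of two projections at time $t$ is distributed as $\|A_t\|_\alpha w$, whatever the signs in $A_t$.

### 1.3 Comparisons with Previous Studies

**Projections.** Symmetric stable projections [12] need $O(\epsilon^{-2}\log(1/\delta))$ samples. For signed data and $1\le\alpha<2$, this is optimal [10]. For non-negative data, [16] obtained $O(\epsilon^{-1}\log(1/\delta))$ as $\Delta\to0$.

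For $\alpha<1$, this was improved to $O(\nu^{-2}\log(1/\delta))$ when $\nu<1$ [19], and to about $\log(1/\delta)/\log\nu$ for fixed $\epsilon$ as $\Delta\to0$ [18]. For $\alpha>1$, the numerically computed variances in [17] suggest similar behavior. Clifford and Cosma [9] treated the Shannon limit directly. We know of no earlier lower bound on the number of projections that captures the dependence on $\Delta$.

**Bits.** For fixed $\alpha$ and unrestricted Turnstile streams, $\Theta(\epsilon^{-2}\log n)$ bits is optimal [15]. For insertion-only streams, the known lower bound is $\Omega(\epsilon^{-2}+\log n)$ [1, 21].

For $\alpha<1$, Jayaram and Woodruff [14] came close to this lower bound, with
$$O\left(\epsilon^{-2}\left(\log\log n+\log\tfrac1\epsilon\right)+\tfrac{\log(1/\epsilon)}{\log\log(1/\epsilon)}\log n\right)$$
bits. The last term disappears if a random oracle is free. For $1<\alpha<2$, a bound $\tilde O(\epsilon^{-2}+\log n)$ was known only for randomly ordered streams [6].

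Braverman and Zamir [7] proved that $\Omega(\epsilon^{-2}\log(\epsilon^2n))$ bits are necessary at $\alpha=2$. Their first version claimed the same for $1<\alpha<2$, and an erratum withdrew that claim. Theorem 2 shows that no such extension holds.

### 1.4 Two Optimal Bounds

**Theorem 1 (sample complexity).** *Let $\epsilon,\delta\le c$, and put*
$$k^*=1+\frac{\log(1/\delta)}{\log(1+\nu^2)} .$$
*CC is $(\epsilon,\delta)$-accurate with $O(k^*)$ projections. If $D\ge C2^{C\nu}k^*$, every $(\epsilon,\delta)$-accurate linear sketch has $\Omega(k^*)$ projections.*

The main new content is the lower bound. For $\alpha<1$, the upper bound is essentially that of [18, 19]. The requirement that $D$ be exponential in $\nu$ is necessary, because $F_{(1)}^\alpha$ is already accurate when $\log D\le\nu/2$.

**Theorem 2 (space complexity).** *For streams with bounded deletions, $F_{(\alpha)}$ can be estimated within a factor $1\pm\epsilon$, with probability at least $0.9$, in one pass and*
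$$O\left(\Delta^2/\epsilon^2+\log n\right)$$
*bits. If $n^{-1/2}\le\nu\le c$, this is optimal even for insertion-only streams.*

In particular, the insertion-only space complexity is $\Theta(\epsilon^{-2}+\log n)$ in this range for every fixed $\alpha\in(0,2)\setminus\{1\}$.

We first build the algorithm with a read-only random table, and then remove the table's randomness by Newman's argument [20]. That step is non-uniform, whereas [14, 15] give explicit hash functions. Our constants are also large. We make no claim about running time or practical performance.

### 1.5 Paper Organization

Section 2 introduces the *phase* estimator and proves Theorem 1. Section 3 develops a *multilevel* version of it and proves Theorem 2. Section 4 treats entropy. The lemmas are proved in the appendices.

## 2 The Phase Estimator

We begin with tail bounds that are uniform near $\alpha=1$. Centering at $\tau$ is classical [22].

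**Lemma 1.** *Let $r,r'\sim S(\alpha,1,1)$ be independent, and let $w=r-r'$. For all $\lambda>0$,*
$$\Pr(|r-\tau|>\lambda)\le C\lambda^{-a/2},\qquad \Pr(|w|>\lambda)\le C\lambda^{-\alpha},\qquad \Pr(|w|\le\lambda)\le C\lambda .$$
*Also, $|\tau(u^\alpha-u)|\le Cu^{a/2}$ for $0<u\le1$.*

**Proof:** See Appendix A. $\Box$

The log-cosine estimator of [15] reads $F_{(\alpha)}$ from the modulus of a characteristic function. For skewed projections, the phase is more sensitive by a factor $|\tau|\asymp1/\Delta$.

Take projections $x_0,\dots,x_k$ and put $X_j=x_j-x_0$. Let $\Lambda$ be a rough estimate of $\sigma$, independent of these projections, such that for some constant $C_0$ the event
$$\mathcal E=\{\sigma/C_0\le\Lambda\le C_0\sigma\}$$
has probability at least $0.99$. With $c_0>0$ small in terms of $a$ and $C_0$, define
$$s=\frac{c_0}{\Lambda},\qquad \bar\phi=\frac1k\sum_{j=1}^ke^{\mathrm isX_j},\qquad \hat F_{(\alpha)}=\frac{s\hat x_0+\arg\hat\phi}{\tau s^\alpha}.\tag{1}$$
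Here $\arg$ is the principal argument, and $\hat x_0,\hat\phi$ are approximations to $x_0,\bar\phi$. They are exact in this section.

**Lemma 2.** *There is an event of probability at least $0.97$, contained in $\mathcal E$, on which the following holds. If $k^{-1/2}\le\zeta\le1/200$, $|\hat\phi-\bar\phi|\le\zeta$ and $|\hat x_0-x_0|\le\zeta\sigma$, then*
$$|\hat F_{(\alpha)}-F_{(\alpha)}|\le C\Delta\zeta F_{(\alpha)} .$$

**Proof:** See Appendix A. $\Box$

The next two lemmas apply to any $(\epsilon,\delta)$-accurate linear sketch with $k\ge1$ projections.

**Lemma 3.** *There is a constant $\nu_0>0$ such that, if $\nu\le\nu_0$ and $D\ge Ck$, then $\delta\ge c\exp(-Ck\nu^2)$.*

**Proof:** See Appendix B. $\Box$

**Lemma 4.** *If $\nu\ge\nu_0$, $\epsilon\le c$ and $D\ge C2^{C\nu}k$, then $\delta\ge(2+\nu)^{-Ck}$.*

**Proof:** See Appendix C. $\Box$

**Proof of Theorem 1:** For the lower bound we may assume $1\le k\le k^*$, and then Lemmas 3 and 4 give $k=\Omega(k^*)$.

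For the upper bound, let $\Lambda$ be the absolute difference of two extra projections. Lemma 1 gives $\Pr(\mathcal E)\ge0.99$ for a suitable $C_0$. By Lemma 2, $O(1+\nu^{-2})$ projections succeed with probability $0.97$. The median of $O(\log(1/\delta))$ repetitions proves the claim when $\nu$ is bounded.

Now let $\nu$ exceed a large constant, and write $x_j=\sigma(\tau+Z_j)$. The estimate $|x_j/\tau|^\alpha=F_{(\alpha)}|1+Z_j/\tau|^\alpha$ fails only if $|Z_j|>c\nu$. This has probability $p\le C\nu^{-a/2}$. The median of $k$ such estimates fails with probability at most $(4p)^{k/2}\le\nu^{-ak/8}$. $\Box$

## 3 The Multilevel Estimator

Storing the projections directly costs $O(\log n)$ bits each. For $\alpha>1$, the updates to $X_j$ largely cancel: their absolute values can sum to a polynomial factor more than $\sigma$. Rounding after every update therefore adds too much noise. We instead replace the stream by one with very few updates.

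### 3.1 The Variation of a Projection

Put $q=2-a/4$. For a real path $X$, let
$$V(X)=\sup_{t_0<t_1<\cdots}\Big(\sum_p|X(t_p)-X(t_{p-1})|^q\Big)^{1/q}.$$

**Lemma 5.** *Suppose the stream has bounded deletions, and let $X(t)$ be the difference of two independent projections. Then $\Pr(V(X)>\lambda\sigma)\le C\lambda^{-a/2}$ for all $\lambda>0$.*

**Proof:** See Appendix D. $\Box$

Chaining was used to bound the supremum of such paths in [2, 5]. Superadditivity of moments was used to bound rounding noise in distributed protocols in [14]. Our proof uses both ideas.

What matters is that $q<2$. A path with $V(X)\le1$ makes at most $\eta^{-q}$ moves of size $\eta$, so the squares of those moves sum to at most $\eta^{2-q}$. For small $\eta$, it is enough to observe each move of a vector path in a single random coordinate.

### 3.2 A Filter That Shortens a Stream

Fix $b=\lceil16/(2-q)\rceil$ and $K=2b+11$. Let $M\ge16$ and $g\le M$ be integers, let $0<h\le1$, and put $\eta=M^{-b}$.

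The *filter with parameter $M$* reads the increments of a path $U(t)\in h\mathbb Z^g$, with $U(0)=0$, and cuts time into blocks. For block $p$, the random table supplies an index $J_p\in\{1,\dots,g\}$ and vectors $\theta_{p,1},\dots,\theta_{p,K}\in\{1,\dots,M\}^g$, all uniform and independent.

Let $t_{p-1}$ be the end of the previous block, with $t_0=0$, and put $W(t)=U(t)-U(t_{p-1})$. The filter stores only

- the block number $p$;
- the $K$ *clocks* $\langle\theta_{p,l},W(t)\rangle$;
- the *probe* $W_{J_p}(t)$.

If update $t$ makes some clock exceed $\eta$ in absolute value, the block ends and $t_p=t$. The filter then emits the vector
$$g\,W_{J_p}(t-1)\,\mathbf e_{J_p}+\big(U(t)-U(t-1)\big),\tag{2}$$
rounded to $M^{-K}\mathbb Z^g$, and starts the next block. Here $\mathbf e_j$ is the $j$th unit vector. At all other times the filter emits zero.

If the filter would have to store a probe larger than $2\eta$ in absolute value, or a block number above $M^K$, it stops and emits zeros from then on. Let $\tilde U(t)$ be the sum of the vectors emitted up to time $t$. The filter does not store this sum.

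**Lemma 6.** *The filter uses $O(\log(M/h))$ bits on every input. Suppose $U$ is fixed, and some path $Y$ in $\mathbb R^g$ satisfies*
$$\max_jV(Y_j)\le M,\qquad \max_t\|U(t)-Y(t)\|_\infty\le M^{-K}.$$
*Then $\max_t\|\tilde U(t)-Y(t)\|_\infty\le1/M$ with probability at least $1-1/M$.*

**Proof:** See Appendix E. $\Box$

### 3.3 A Tree of Filters

A single filter would still leave about $\log k$ bits per projection. To remove this factor, we chain filters together. Put
$$M_\ell=2^{4K^\ell},\qquad g_\ell=(2K^2)^\ell,\qquad k=g_L,\qquad h=\frac1{nM_{L+1}} .$$
Then $g_\ell\le M_\ell$ and $M_{\ell+1}=M_\ell^K$. For $0\le\ell\le L$, divide $\{1,\dots,k\}$ into consecutive *level-$\ell$ groups* of size $g_\ell$. The algorithm has four parts.

**Three long registers.** The first holds $F_{(1)}$. The second holds $\sum_t(r_{i_t0}-\tau)I_t$. The third holds $X_*(t)$, the difference of two extra projections. In the last two, each increment is rounded to a multiple of $h$, so the total error is at most $1/M_{L+1}\le1/k$. Let $\hat x_0$ be $\tau F_{(1)}$ plus the second register. Since $\sigma\ge1$, we have $|\hat x_0-x_0|\le\sigma/k$.

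By Lemma 1 and a union bound over the entries, these registers stay below $n^C$ in absolute value with probability $0.99$. The algorithm gives up otherwise. We analyze it without this cap and add $0.01$ to the failure probability.

**The scale.** Let $\tilde X_*$ denote the third register. Let $\Lambda(t)$ be the least power of two that is at least $1+\max_{t'\le t}|\tilde X_*(t')|$, and put $\Lambda=\Lambda(m)$. Then
$$|X_*(t)|\le\Lambda(t)\le4+2V(X_*).\tag{3}$$
By Lemmas 1 and 5, $\Pr(\mathcal E)\ge0.99$ for a suitable $C_0$. An *epoch* is a maximal run of updates with the same value of $\Lambda(t)$, which we call its *scale*. On each update, $\Lambda(t)$ is computed first.

**The filters.** Each level-$\ell$ group has its own filter, with parameter $M_\ell$ and independent randomness. All filters restart with fresh randomness at the start of each epoch.

The level-$L$ filter receives the increments of $(X_1(t),\dots,X_k(t))$, divided by the current scale and rounded to $h\mathbb Z^k$. Every other filter receives its own coordinates of the vector emitted by its parent group. An update passes through the whole tree before the next one arrives.

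**The counters.** Counter $(j,\ell)$ keeps one sum for each epoch whose scale is at least $\Lambda(t)/\sqrt{M_\ell}$, and discards older epochs. This sum adds up coordinate $j$ of the level-$\ell$ output during that epoch, saturating at $\pm2M_\ell$. At the end, let $z_j^{(\ell)}$ be the total of the retained sums, each multiplied by the scale of its epoch.

The values $z_j^{(\ell)}$ are defined for all $j$ and $\ell$, but we maintain only some of them. We keep counter $(j,0)$ for every $j$. For each group $G$ of level $\ell\ge1$, the table supplies an independent uniform index $j_G\in G$, and we keep counters $(j_G,\ell)$ and $(j_G,\ell-1)$.

With $f(z)=e^{\mathrm isz}$, the *multilevel estimator* is (1) with
$$\hat\phi=\frac1k\sum_{j=1}^kf\big(z_j^{(0)}\big)+\sum_{\ell=1}^L\frac{g_\ell}k\sum_{G\text{ of level }\ell}\Big[f\big(z_{j_G}^{(\ell)}\big)-f\big(z_{j_G}^{(\ell-1)}\big)\Big].\tag{4}$$
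This telescoping sum is the device of multilevel Monte Carlo [11]: a few precise counters correct the bias of many coarse ones.

**Lemma 7.** *The algorithm keeps $O(k+\log n)$ bits, and*
$$\mathrm E\big[1_{\mathcal E}\,|\hat\phi-\bar\phi|^2\big]\le C/k .$$

**Proof:** See Appendix F. $\Box$

### 3.4 The Space Complexity

**Proof of Theorem 2:** Choose the least $L$ with $g_L\ge C(1+\nu^{-2})$, for a sufficiently large $C$. Apply Lemma 7, Markov's inequality, and Lemma 2 with $\zeta=O(k^{-1/2})$. For each stream, the algorithm is correct with probability at least $0.95$ over the random table. It keeps $O(\nu^{-2}+\log n)$ bits.

There are $2^{O(n\log n)}$ possible streams. Draw $Cn\log n$ independent tables. By Hoeffding's inequality and a union bound, some outcome has the property that every admissible stream is handled correctly by at least $90\%$ of the tables. Build these tables into the transition function. The algorithm picks one at random and stores its index in $O(\log n)$ bits.

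For the lower bound we use the standard reductions [1, 21], keeping track of $\Delta$. Alice and Bob hold $y,y'\in\{0,1\}^N$, where $2N\le n$. Alice inserts the items $(i,y_i)$ and sends the memory state to Bob, who inserts the items $(i,y'_i)$. If $d_H$ is the Hamming distance between $y$ and $y'$, then
$$F_{(\alpha)}=2^\alpha N+(2-2^\alpha)d_H\le4N .$$
Since $|2-2^\alpha|\ge\Delta$, Bob learns $d_H$ within $4N\nu$.

With $N=\lfloor\nu^{-2}/64\rfloor$, he distinguishes $d_H\le N/2-\sqrt N$ from $d_H\ge N/2+\sqrt N$. This requires $\Omega(N)$ bits [8, 21].

With $N=\lfloor n/2\rfloor$, he tests equality on a code of size $2^{\Omega(N)}$ and minimum distance $N/4$. With private coins, this requires $\Omega(\log N)$ bits, as in [1]. $\Box$

## 4 The Rényi and Shannon Entropies

Let $H_1$ be the Shannon entropy of $A/F_{(1)}$. For $\alpha\ne1$, let
$$H_\alpha=\frac1{1-\alpha}\log\frac{F_{(\alpha)}}{F_{(1)}^\alpha}.$$

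**Corollary.** *Let $\alpha\in[a,2-a]$ and $0<\nu\le1$. For streams with bounded deletions, $H_\alpha$ can be estimated within $\pm\nu$, with probability $0.9$, in $O(\nu^{-2}+\log n)$ bits. This is optimal for $n^{-1/2}\le\nu\le c$.*

**Proof:** For $\alpha\ne1$, use Theorem 2 with $\epsilon=\nu\Delta/2$. For given $n$ there are finitely many inputs, so $H_\alpha\to H_1$ uniformly as $\alpha\to1$. The space bound does not depend on $\Delta$, so it holds for $H_1$ as well.

In the reductions of Section 3.4, $F_{(1)}=2N$ is known. An estimate of $H_\alpha$ therefore gives $F_{(\alpha)}$ within a factor $1\pm2\nu\Delta$. For $\alpha=1$, those streams have $H_1=\log N+(d_H/N)\log2$, and the same reductions apply. $\Box$

For $H_1$, the bound in [14] is $O(\nu^{-2}(\log\log n+\log(1/\nu)))$ bits with a free random oracle. Removing the oracle as in Section 3.4 adds $O(\log n)$ bits to that bound.

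## 5 Conclusion

For non-negative data, the cost of estimating $F_{(\alpha)}$ depends on $\epsilon$ and $\Delta$ only through their ratio. Skewed stable projections are optimal among linear sketches, up to a constant factor, on both sides of $\alpha=1$. With bounded deletions, each projection needs only a constant number of bits on average, apart from $O(\log n)$ bits shared by all of them.

Two questions remain. One is to replace the non-uniform table by an explicit generator with a seed of $O(\nu^{-2}+\log n)$ bits. The other is to find the rate at which the constant in Theorem 2 must grow as $\alpha\to2$.

## Appendix A. Proofs of Lemmas 1 and 2

**Lemma 1.** For $0<u\le1$, the mean value theorem in the exponent gives $|u^\alpha-u|\le\Delta u^a\log(1/u)$. Hence $|\tau(u^\alpha-u)|\le Cu^{a/2}$.

The characteristic function of $r-\tau$ is $\varphi(u)=\exp(-u^\alpha+\mathrm i\tau(u^\alpha-u))$ for $u>0$. So $|1-\varphi(u)|\le C|u|^{a/2}$ on $[-1,1]$. For $w$, the corresponding bound is $2|u|^\alpha$. Both tail bounds now follow from the truncation inequality
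$$\Pr(|Z|>2/u)\le\frac1u\int_{-u}^u\big(1-\mathrm Ee^{\mathrm ivZ}\big)\,dv .$$
By Fourier inversion, the density of $w$ is at most $\pi^{-1}\int_0^\infty e^{-2u^\alpha}du\le C$. This gives the remaining bound.

**Lemma 2.** Write $u=s\sigma$ and $x_0=\sigma(\tau+Z_0)$. On $\mathcal E$, we have $c_0/C_0\le u\le c_0C_0$. Given $\Lambda$ and $x_0$, the terms of $\bar\phi$ are i.i.d., of modulus one, with mean
$$\phi=e^{-u^\alpha+\mathrm i\vartheta},\qquad \vartheta=\tau s^\alpha F_{(\alpha)}-sx_0=\tau(u^\alpha-u)-uZ_0 .$$

By Lemma 1, $|Z_0|\le C$ with probability $0.99$. On this event and $\mathcal E$, a small $c_0$ ensures that $u\le1$ and $|\vartheta|\le1$. By Chebyshev's inequality, $|\bar\phi-\phi|\le10k^{-1/2}$ with probability $0.99$.

On all three events, $|\hat\phi-\phi|\le11\zeta$ and $|\phi|\ge1/e$. Hence $|\arg\hat\phi-\vartheta|\le C\zeta$, and
$$\frac{|\hat F_{(\alpha)}-F_{(\alpha)}|}{F_{(\alpha)}}\le\frac{u\zeta+C\zeta}{|\tau|u^\alpha}\le C\Delta\zeta .$$

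## Appendix B. Proof of Lemma 3

By averaging, it suffices to give an input distribution on which every fixed pair $(S,\Phi)$ errs with the stated probability. We use three classical facts.

- (Brascamp–Lieb [4].) If a density on a convex set is proportional to $e^{-W}$ and $\nabla^2W\succeq3I$, then $\mathrm{Var}(f)\le\frac13\mathrm E\|\nabla f\|_2^2$.
- (Prékopa; see [4].) Marginals of log-concave densities are log-concave.
- (Borell [3].) If $\xi\ge0$ has a log-concave density, then $\mathrm E\xi^4\le C(\mathrm E\xi)^4$.

**The input.** Let $d=\max(k+1,d_0)$ for a large constant $d_0$. Use $2d$ coordinates and set the others to zero. Draw them independently with density proportional to $(x-1)^3(2-x)^3$ on $(1,2)$. Extra rows only help the sketch. So we may assume that $S$ has $d$ orthonormal rows whose span contains the all-ones vector.

Define
$$\psi(x)=\frac{x^\alpha-x}{\alpha-1},\qquad G(A)=\sum_i\psi(A[i]).$$
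On $[1,2]$ we have $a/4\le\psi''\le2$ and $1\le\psi'\le3$. Also $F_{(\alpha)}=F_{(1)}+(\alpha-1)G\le8d$. The sketch determines $F_{(1)}$, so a correct answer determines $G$ within $8d\nu$.

The vector $SA$ lies in a ball of radius $\sqrt{d/2}$ in $\mathbb R^d$, whose volume is at most $C^d$. So with probability at least $1/2$, the density of $SA$ at its observed value is at least $c^d$. Fix such a value, and let $\mu_0$ be the conditional law of $A$ on the corresponding $d$-dimensional fiber.

For $0\le\lambda\le1$, let $\mu_\lambda\propto e^{-\lambda G}\mu_0$. The input density is at most $C^d$, and $G$ varies by at most $6d$. Hence $\mu_\lambda$ has density at most $C^d$ on the fiber.

**The conditional variance.** We claim that
$$cd\le\mathrm{Var}_{\mu_\lambda}(G)\le Cd\qquad(0\le\lambda\le1).\tag{5}$$
The density of $\mu_\lambda$ is proportional to $e^{-W}$, where $W=\lambda G-3\sum_\ell\log\ell$. Here $\ell$ ranges over the $4d$ affine functions $A[i]-1$ and $2-A[i]$. Since $\nabla^2W\succeq3I$, Brascamp–Lieb gives the upper bound.

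For the lower bound, take expectations under $\mu_\lambda$. Put $v=A-\mathrm EA$, which is tangent to the fiber, and $Q=v\cdot\nabla W-d$. Integration by parts on the fiber gives
$$\mathrm E[Qf]=\mathrm E[v\cdot\nabla f]\qquad\text{for }f=1,\ G,\ Q .$$
There are no boundary terms, because each $\ell$ enters the density to the third power. Thus $\mathrm EQ=0$, and
$$\mathrm{Cov}(Q,G)=\mathrm E\big[v\cdot(\nabla G(A)-\nabla G(\mathrm EA))\big]\ge\tfrac a4\mathrm E\|v\|_2^2,$$
$$\mathrm EQ^2=d+\mathrm E\big[v^{\mathrm T}\nabla^2W\,v\big]\le5d+3\sum_\ell\mathrm E\Big(1-\frac{\mathrm E\ell}{\ell}\Big)^2 .$$

A $d$-dimensional ball of radius $\varrho\sqrt d$ has volume at most $(\varrho\sqrt{2\pi e})^d$. By the density bound, it has mass at most $1/2$ when $\varrho$ is a small constant. Hence $\mathrm E\|v\|_2^2\ge cd$.

If $\ell$ is constant on the fiber, its term in the last sum is zero. Otherwise, delete the factor $\ell^3$ from the density and renormalize. By Prékopa's theorem, $\ell$ then has the law of a log-concave variable $\xi\ge0$. Therefore
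$$(\mathrm E\ell)^2\,\mathrm E\ell^{-2}=\frac{(\mathrm E\xi^4)^2\,\mathrm E\xi}{(\mathrm E\xi^3)^3}\le C,$$
by the inequalities of Borell and Jensen. So $\mathrm EQ^2\le Cd$. Cauchy–Schwarz gives $\mathrm{Var}(G)\ge\mathrm{Cov}(Q,G)^2/\mathrm EQ^2\ge cd$, which proves (5).

**Two incompatible events.** Let $\bar G(\lambda)=\mathrm E_{\mu_\lambda}G$. Since $\bar G'(\lambda)=-\mathrm{Var}_{\mu_\lambda}(G)$,
$$cd\lambda\le\bar G(0)-\bar G(\lambda)\le Cd\lambda .$$
By (5), the event $B_\lambda=\{|G-\bar G(\lambda)|\le C\sqrt d\}$ has $\mu_\lambda(B_\lambda)\ge1/2$.

Take $\lambda=C_1(\nu+d^{-1/2})$, with $C_1\ge1$ so large that the values of $G$ on $B_0$ and on $B_\lambda$ are more than $16d\nu$ apart. Then choose $\nu_0$ and $d_0$ so that $\lambda\le1$. The answer of the sketch is constant on the fiber, so it is wrong throughout $B_0$ or throughout $B_\lambda$.

On $B_\lambda$, Jensen's inequality gives
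$$\frac{d\mu_0}{d\mu_\lambda}=e^{\lambda G}\,\mathrm E_{\mu_0}e^{-\lambda G}\ge e^{\lambda(G-\bar G(0))}\ge e^{-Cd\lambda^2}.$$
Both events thus have $\mu_0$-probability at least $\frac12e^{-Cd\lambda^2}$. It follows that $\delta\ge\frac14e^{-Cd\lambda^2}\ge ce^{-Ck\nu^2}$.

## Appendix C. Proof of Lemma 4

Again fix $(S,\Phi)$. Add the all-ones row, so that $S$ has $d=k+1$ rows. For a large absolute constant $L_0$, put
$$L=\lceil141\nu\rceil+L_0,\qquad N=72L^2d,\qquad \mu=1/6 .$$
Since $\nu\ge\nu_0$ and $\epsilon\le c$, we have $\Delta L\le1$ and $\Delta\le1/4$.

**The input.** Identify $N2^L$ coordinates with the leaves of $N$ complete binary trees of depth $L$. For a node $v$, let $u_v$ be the uniform probability vector on the leaves below it.

Choose a uniformly random root-to-leaf path in each tree. Let $P_j$ be the average of $u_v$ over the $N$ path nodes at depth $j$. Let $\mathcal P$ be the set of the $2NL$ children of path nodes. The input is
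$$P+\sum_{v\in\mathcal T}\omega_vu_v .$$
Here $P$ is $P_0$ or $P_L$ with equal probability, $\mathcal T$ is a uniform $2d$-subset of $\mathcal P$, and the $\omega_v$ are independent exponentials with mean $\mu/d$.

**A small correction hides $P_L-P_0$.** Condition on the paths down to depth $j$. Then
$$P_{j+1}-P_j=\sum_{p=1}^N\xi_py_p,\qquad y_p=\frac{u_{\mathrm{left}(p)}-u_{\mathrm{right}(p)}}{2N}.$$
The $\xi_p$ are independent uniform signs, and left and right denote the two children of the current node in tree $p$.

Let $\Pi$ be the orthogonal projection onto the row space of $[Sy_1,\dots,Sy_N]$. Replacing $\xi$ by $\Pi\xi$ does not change the sketch of the sum, and $\mathrm E\|\Pi\xi\|_2^2\le d$. Summing over $j$, we obtain $\theta\in\mathbb R^{\mathcal P}$ with
$$S(P_L-P_0)=\sum_v\theta_vSu_v\tag{6}$$
and $\mathrm E\|\theta\|_2^2\le Ld/(2N^2)$.

With probability at least $1/2$ over the paths, $\|\theta\|_2^2\le Ld/N^2$. Fix such paths. Then $\|\theta\|_2^2\le\mu^2/d$, and $\|\theta\|_1\le\mu$ by Cauchy–Schwarz.

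We now make $\theta$ sparse. If more than $d$ entries satisfy $0<|\theta_v|<\mu/d$, their vectors $Su_v$ are linearly dependent. Move these entries along a dependence, in a direction that does not increase $\|\theta\|_1$, until one of them reaches $0$ or $\pm\mu/d$. Repeat this while possible.

At most $d$ entries can have $|\theta_v|\ge\mu/d$. So the final $\theta$ satisfies (6), has at most $2d$ nonzero entries, and has $\|\theta\|_1\le\mu$ and $\|\theta\|_2^2\le3\mu^2/d$.

Fix a $2d$-set $\mathcal T$ containing its support. For $\omega\in[0,\mu/d]^{\mathcal T}$, put
$$B=\sum_{v\in\mathcal T}(\omega_v+\theta_v^+)u_v,\qquad B'=\sum_{v\in\mathcal T}(\omega_v+\theta_v^-)u_v .$$
By (6), the inputs $A=P_0+B$ and $A'=P_L+B'$ have the same sketch. In particular, $B$ and $B'$ have the same total mass $\zeta\le3\mu=1/2$. Each leaf lies below at most $L$ nodes of $\mathcal P$, so
$$N\|B\|_2^2\le NL\|\omega+\theta^+\|_2^2\le10NL\mu^2/d=20L^3 .$$

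**The moments differ.** Let $\chi(x)=\int_1^xy^{\alpha-2}dy$ and $\Psi(A)=\sum_iA[i]\,\chi(NA[i])$. Then
$$N^{\alpha-1}F_{(\alpha)}=F_{(1)}+(\alpha-1)\Psi .\tag{7}$$
The function $x\chi(Nx)$ is convex and vanishes at zero. Hence $\Psi$ is convex and superadditive on non-negative vectors.

We have $\Psi(P_L)=0$ and $\Psi(P_0)=-\Gamma$, where $\Gamma=-\chi(2^{-L})$. Since $\Delta L\le1$, we have $L/3\le\Gamma\le2L$. By Jensen's inequality and $|\zeta\chi(\zeta)|\le1$,
$$\min\{\Psi(B),\Psi(B')\}\ge\zeta\chi(\zeta2^{-L})=-\zeta\Gamma+2^{-L(\alpha-1)}\zeta\chi(\zeta)\ge-\Gamma/2-2 .$$
Superadditivity gives $\Psi(A')\ge-\Gamma/2-2$ and $\Psi(A)\ge-3L-2$.

In the other direction, $\chi(x)\le4x^{1/4}$. Convexity and Hölder's inequality give
$$\Psi(A)\le\tfrac12\Psi(2P_0)+\tfrac12\Psi(2B)\le-\Gamma+2+4\big(2N\|B\|_2^2\big)^{1/4}\le-\Gamma+2+11L^{3/4}.$$
For large $L_0$, it follows that $\Psi(A)\le0$ and $\Psi(A')-\Psi(A)\ge L/7$. By (7),
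$$N^{\alpha-1}F_{(\alpha)}(A)\le5,\qquad N^{\alpha-1}\big|F_{(\alpha)}(A')-F_{(\alpha)}(A)\big|\ge\Delta L/7>20\epsilon .$$
An answer that is correct for both inputs would force $|F_{(\alpha)}(A')-F_{(\alpha)}(A)|\le4\epsilon F_{(\alpha)}(A)$. So for every $\omega$ in the box, the sketch errs on $A$ or on $A'$.

**The error probability.** The set $\mathcal T$ is drawn with probability $\binom{2NL}{2d}^{-1}\ge(72eL^3)^{-2d}$. The box has volume $(\mu/d)^{2d}$. The density of the weights at $\omega+\theta^\pm$ is at least $(d/\mu)^{2d}e^{-3d}$. Including the choices of the paths and of $P$,
$$\delta\ge\tfrac14(72eL^3)^{-2d}e^{-3d}\ge(2+\nu)^{-Ck}.$$

## Appendix D. Proof of Lemma 5

Write $X(t)=\sum_iw_iA_t[i]$, with $w_i$ i.i.d. as in Lemma 1. The insertions and the deletions form two coordinatewise non-decreasing paths, each with final $\ell_\alpha$ size at most $\rho\sigma$. Since $V$ is a seminorm, it suffices to treat insertion-only streams.

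Let $\gamma=2-a/2$, so that $1<\gamma<q$ and $\gamma-\alpha\ge a/2$. Put $y_t[i]=|w_i|A_t[i]$ and $R=\|y_m\|_\gamma$. Integrating the tail bound for $w$ gives $\mathrm E\min(1,|xw|^\gamma)\le C|x|^\alpha$. Hence
$$\Pr(R>\lambda\sigma)\le\sum_i\mathrm E\min\Big(1,\Big|\frac{w_iA[i]}{\lambda\sigma}\Big|^\gamma\Big)\le C\lambda^{-\alpha}.\tag{8}$$

Condition on all the $|w_i|$. The signs remain independent and uniform. Interpolate $y_t$ linearly, and reparametrize it by $u=\|y_t\|_\gamma^\gamma/R^\gamma\in[0,1]$. Since $(x'-x)^\gamma\le x'^\gamma-x^\gamma$ for $0\le x\le x'$,
$$\|y(u')-y(u)\|_2\le\|y(u')-y(u)\|_\gamma\le R|u'-u|^{1/\gamma}.$$

Let $\xi_l$ be the largest absolute increment of $X$ over the $2^l$ dyadic intervals of length $2^{-l}$. Sums of random signs are subgaussian, so $\mathrm E\xi_l\le CR\sqrt{l+1}\,2^{-l/\gamma}$. Since $q>\gamma$, the variable $\Xi=\sum_{l\ge0}2^{l/q}\xi_l$ has $\mathrm E\,\Xi\le CR$.

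If $2^{-l-1}<|u'-u|\le2^{-l}$, dyadic decomposition and continuity give
$$|X(u')-X(u)|\le2\sum_{l'\ge l}\xi_{l'}\le4\,\Xi\,|u'-u|^{1/q}.$$
Thus $V(X)\le4\,\Xi$, and $\Pr(V(X)>\sqrt\lambda R)\le C\lambda^{-1/2}$. Combining this with (8), applied at $\sqrt\lambda$, proves the lemma for $\lambda\ge1$. For $\lambda<1$ the claim is trivial.

## Appendix E. Proof of Lemma 6

The filter stores $K+1$ multiples of $h$ in $[-1,1]$, an integer at most $M^K$, and a stop flag. This gives the space bound. We analyze the filter without the stopping rule, and check that the rule is not triggered on the good event below.

**There are few blocks.** Each clock is at most $M^2\|W(t)\|_\infty$ in absolute value. So over every completed block, some coordinate of $Y$ moves by at least
$$\eta M^{-2}-2M^{-K}\ge\eta M^{-3}.$$
The number $N$ of completed blocks therefore satisfies $N(\eta M^{-3})^q\le gM^q$. For every outcome of the randomness,
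$$N\le M^{9+bq}\le M^{K-2}.\tag{9}$$

**Blocks end in time.** Condition on the randomness of the blocks before block $p$. This determines the first time $t'>t_{p-1}$, if there is one, at which $\|U(t')-U(t_{p-1})\|_\infty>2\eta$. Let $j$ be a coordinate where this happens.

Given the other entries of $\theta_{p,l}$, at most one value of its $j$th entry leaves clock $l$ in $[-\eta,\eta]$ at time $t'$. So the block continues past $t'$ with probability at most $M^{-K}$.

By (9), except with probability $2M^{-2}$, we have $\|W(t)\|_\infty\le2\eta$ at every time at which a block does not end. On this event the stopping rule is never triggered.

**The sampling noise is small.** Condition on clock vectors for which this event holds. The blocks are now fixed, and the $J_p$ are still independent and uniform.

Let $y_p=U(t_p-1)-U(t_{p-1})$, so that $\|y_p\|_\infty\le2\eta$. In coordinate $j$, the vector (2) differs from $U(t_p)-U(t_{p-1})$ by $(g1_{\{J_p=j\}}-1)\,y_p[j]$. These errors are independent over $p$, with mean zero and variance at most $4g\eta^2$.

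Apply Kolmogorov's maximal inequality and take a union bound over $j$. Some partial sum exceeds $1/(2M)$ in absolute value with probability at most
$$g\cdot4M^2\cdot4g\eta^2N\le16M^{13-b(2-q)}\le16M^{-3}.$$

The total failure probability is at most $2M^{-2}+16M^{-3}\le1/M$. Otherwise, at every time, the errors from sampling, rounding, the unfinished block and the input sum to at most
$$\frac1{2M}+NM^{-K}+2\eta+M^{-K}\le\frac1M .$$

## Appendix F. Proof of Lemma 7

**Space.** The long registers, the scale and the level-$L$ filter take $O(\log n+K^L)=O(\log n+k)$ bits.

A filter at level $\ell<L$ has input grid $M_{\ell+1}^{-K}$, so it takes $O(K^\ell)$ bits. A level-$\ell$ counter holds at most $2K^\ell+1$ sums of $O(K^\ell)$ bits each. These filters and the maintained counters take
$$\sum_{\ell=0}^L\frac k{g_\ell}\,O(K^{2\ell})=O\Big(k\sum_{\ell\ge0}2^{-\ell}\Big)=O(k)$$
bits in total.

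**One counter.** We show that for all $j$ and $\ell$,
$$\mathrm E\Big[1_{\mathcal E}\,\big|f(z_j^{(\ell)})-f(X_j)\big|^2\Big]\le CM_\ell^{-a/8}.\tag{10}$$
Write $M=M_\ell$. Since $M_\ell$ grows doubly exponentially and $g_\ell$ only exponentially,
$$\sum_{\ell'\ge0}g_{\ell'+1}M_{\ell'}^{-a/8}\le C.\tag{11}$$

*Discarded epochs.* Let $t'$ be the last time with $\Lambda(t')<\Lambda/\sqrt M$, or $0$ if there is none. Let $t''$ be the first time with $\|A_{t''}\|_\alpha\ge M^{-1/4}\sigma$. The time $t''$ is deterministic.

If $\mathcal E$ holds and $t'\ge t''$, then (3) gives
$$|X_*(t'')|\le\Lambda(t')<C_0M^{-1/4}\|A_{t''}\|_\alpha .$$
By Lemma 1, this has probability at most $CM^{-1/4}$.

The time $t'$ depends only on $X_*$, which is independent of the path $X_j$. Given any value $t'<t''$, Lemma 1 shows that $|X_j(t')|\le M^{-1/8}\sigma$, except with probability $CM^{-a/8}$.

*Retained epochs.* Consider the event that
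$$V(X_{j'})\le\sigma\sqrt{M_{\ell'}}/C_0$$
for every $\ell\le\ell'\le L$ and every $j'$ in the level-$\ell'$ group containing $j$. By Lemma 5 and (11), it fails with probability at most
$$C\sum_{\ell'\ge\ell}g_{\ell'}M_{\ell'}^{-a/4}\le CM^{-a/8}.$$

Condition on all the projections, and suppose that this event and $\mathcal E$ hold. Each retained epoch has scale at least $\sigma/(C_0\sqrt M)$. Fix one such epoch. Let $Y$ be the path $(X_1,\dots,X_k)$ during that epoch, minus its value just before the epoch, divided by the scale. Then $V(Y_{j'})\le M_{\ell'}$ throughout the level-$\ell'$ group containing $j$.

The input to level $L$ is within $nh=M_L^{-K}$ of $Y$. Apply Lemma 6 to the filters containing $j$, from level $L$ down to level $\ell$, conditioning each time on the higher filters. Success at level $\ell'+1$ gives error at most $1/M_{\ell'+1}=M_{\ell'}^{-K}$, which is the hypothesis needed at level $\ell'$.

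Over all retained epochs, the failure probability is at most
$$(2K^\ell+1)\sum_{\ell'\ge\ell}M_{\ell'}^{-1}\le CM^{-1/2}.$$
On success, the level-$\ell$ output stays within $1/M$ of $Y_j$, and $|Y_j|\le M$. So the counter does not saturate.

The scales are distinct powers of two, so they sum to at most $2\Lambda$. Hence on $\mathcal E$, outside an event of probability $CM^{-a/8}$,
$$s\,\big|z_j^{(\ell)}-X_j\big|\le s\big(M^{-1/8}\sigma+2\Lambda/M\big)\le CM^{-1/8}.$$
Since $|f|=1$ and $f$ is $s$-Lipschitz, (10) follows.

**The telescoping sum.** Condition on everything except the indices $j_G$. The mean of (4) is then $k^{-1}\sum_jf(z_j^{(L)})$, and its variance is at most
$$\sum_{\ell=1}^L\frac{g_\ell}{k^2}\sum_{j=1}^k\big|f(z_j^{(\ell)})-f(z_j^{(\ell-1)})\big|^2 .$$
The squared distance from this mean to $\bar\phi$ is at most $k^{-1}\sum_j|f(z_j^{(L)})-f(X_j)|^2$. Using (10), (11) and $k=g_L$, we conclude that
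$$\mathrm E\big[1_{\mathcal E}\,|\hat\phi-\bar\phi|^2\big]\le\frac Ck\sum_{\ell=1}^Lg_\ell M_{\ell-1}^{-a/8}+CM_L^{-a/8}\le\frac Ck .$$
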